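\documentclass{amsart}
\usepackage[a4paper,hmargin=3cm,vmargin=3.5cm]{geometry}
\usepackage{amssymb,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\pgot}{\mathfrak{p}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\arcosh}{\operatorname{arcosh}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Proper minimal surfaces above a half catenoid]{Proper minimal surfaces of arbitrary conformal type above a half catenoid}
\author{Claude}
\date{Autonomous unpublished manuscript}

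\begin{abstract}
Given an open Riemann surface $\Ncal$ and a number $a>0$, we find a conformal minimal immersion $X=(X_1,X_2,X_3):\Ncal\to\R^3$, with any prescribed flux, for which $X_3+a\log(1+|(X_1,X_2)|)$ is positive and proper. This disproves Meeks' conjecture on the parabolicity of proper minimal surfaces above a negative half catenoid.

We obtain the same result for the function $X_3+a\max\{X_1-|X_2|^\alpha,0\}$, $0<\alpha<1$, which strengthens the wedge theorem of Alarc\'on and L\'opez. Both the logarithmic rate and the range of $\alpha$ are optimal.
\end{abstract}

\maketitle

\section{Introduction}

The Half Space Theorem of Hoffman and Meeks \cite{HM} says that planes are the only properly immersed minimal surfaces without boundary in a half space of $\R^3$. It is natural to ask how much a half space has to be enlarged before other surfaces appear, and which conformal structures they can have. Recall that an open Riemann surface is \emph{parabolic} when all its negative subharmonic functions are constant, and that a surface with boundary is parabolic when its bounded harmonic functions are determined by their boundary values. The remaining ones are \emph{hyperbolic}.

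Morales \cite{Mo} constructed a proper conformal minimal immersion of the unit disc. Alarc\'on and L\'opez \cite[Theorem I]{AL} then proved that every open Riemann surface has a conformal minimal immersion $X$, with any flux, such that $X_3+a|X_1|$ is positive and proper, where $a>0$ is arbitrary. So every conformal type occurs in every wedge of angle greater than $\pi$. Proper minimal surfaces of arbitrary conformal type have since been obtained in higher dimensions \cite{AFL1}, in every homotopy class \cite{Vr}, and in families \cite{AF2}. As to their position in space, the closest results are those of Drinovec Drnov\v sek and Forstneri\v c \cite{DF1,DF2}. They treat complements of convex sets, complements of compact minimally convex sets, and certain domains swept out by planes.

We show that a half space needs to be enlarged by far less than a wedge (see Theorem \ref{th:main}). Write $t^+=\max\{t,0\}$.

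\begin{quote}
{\bf Theorem I.} {\em Let $a>0$ and $0<\alpha<1$, and let $u:\R^2\to[0,\infty)$ be either of the functions
\begin{align}
u(x_1,x_2)&=a\log\Big(1+\sqrt{x_1^2+x_2^2}\Big),\tag{log}\\
u(x_1,x_2)&=a\big(x_1-|x_2|^\alpha\big)^+.\tag{lin}
\end{align}
Let $\Ncal$ be an open Riemann surface and $\pgot:H_1(\Ncal,\Z)\to\R^3$ a homomorphism. Then there is a conformal minimal immersion $X=(X_1,X_2,X_3):\Ncal\to\R^3$ with flux $\pgot$ such that $X_3+u(X_1,X_2):\Ncal\to\R$ is positive and proper.}
\end{quote}

In particular, $X$ is proper in $\R^3$ and lies in the domain $\{x_3>-u(x_1,x_2)\}$. In case (lin) we have $u\le a|x_1|$, so Theorem I contains \cite[Theorem I]{AL}, and with it the properness of $(X_1,X_3):\Ncal\to\R^2$. In case (log), the depth of the surface below a plane is reduced from linear to logarithmic; here we make no claim about planar projections. In both cases the only planes in the domain are horizontal, and the closed convex hull of its complement is a half space. The results quoted above therefore do not apply.

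Confining a proper minimal surface often forces it to be parabolic. This happens for surfaces with boundary in a half space \cite{CKMR}, and under suitable two-sided sublinear bounds on $x_3$ \cite{Ne}; see \cite{CM} for the related area growth estimate. It also happens for nonflat surfaces above the graph of $-|(x_1,x_2)|^\alpha$ whose Gauss map takes values in a hyperbolic open subset of the sphere \cite{LP}. A conjecture of Meeks, recorded in \cite[Section 1]{AL}, predicts parabolicity for all properly immersed minimal surfaces above a negative half catenoid. Since
\[
a\arcosh(r/a)\ge a\log(1+r)-a\log(1+a)\quad\text{for } r\ge a,
\]
case (log) and a vertical translation give the following answer.

\begin{quote}
{\bf Corollary.} {\em Every open Riemann surface admits a proper conformal minimal immersion into $\R^3$ lying above any given negative half catenoid, closed up by the flat disc spanning its neck. In particular, Meeks' conjecture is false.}
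\end{quote}

The unit disc gives a counterexample without boundary, and its restriction to $\{1/2\le|z|<1\}$ gives one with compact boundary.

Neither case of Theorem I can be improved in its order of growth. If $|x_2|^\alpha$ is replaced by $b|x_2|$ in (lin), however small $b>0$ is, the domain contains no proper minimal surface other than planes (Theorem \ref{th:sharp}). For rotational graphs we obtain a complete description.

\begin{quote}
{\bf Theorem II.} {\em Let $f:[0,\infty)\to\R$ be continuous, and set $\Omega_f=\{x_3>-f(|(x_1,x_2)|)\}$. The following are equivalent.
\begin{enumerate}[\rm(a)]
\item $\liminf_{r\to\infty}f(r)/\log r>0$.
\item $\Omega_f$ contains a connected nonflat minimal surface without boundary which is properly immersed in $\R^3$.
\item Every open Riemann surface admits a proper conformal minimal immersion into $\R^3$, with any prescribed flux, whose image lies in $\Omega_f$.
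\end{enumerate}}
\end{quote}

The new implication is (a)$\Rightarrow$(c). The necessity of (a) is a variation on the catenoid barrier argument of \cite{HM}.

The construction in \cite{AL} alternates between two tilted half spaces, and our domains contain none. We work with the single height function $X_3$, and at each stage we make it large on the whole boundary of a compact region, except at finitely many simple poles. Near these poles the surface follows an explicit model along which $X_3+u(X_1,X_2)\to+\infty$. In case (log) the model is a half plane spiralling down a widening catenoid. To pass to a larger region, the poles are carried to its boundary by a change of parameter. The rest of the set where $X_3$ is low can then be enclosed in discs disjoint from the previous surface, and new copies of the model are placed on them.

Several tools are borrowed. Runge approximation with one coordinate fixed, and the way periods are corrected, come from \cite{AL}; we redo this for Weierstrass data with singularities on the boundary. The change of parameter is the method of exposing points of Forstneri\v c and Wold \cite{FW}, which was used in \cite{AF1} to keep control of a conformal structure. We also use the L\'opez--Ros deformation \cite{LR}.

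Section \ref{sec:riemann} lists the facts on Riemann surfaces that we quote. Section \ref{sec:wei} introduces the model singularities, and Section \ref{sec:approx} develops approximation in their presence. Theorem I is proved in Section \ref{sec:main} and Theorem II in Section \ref{sec:sharp}.

\section{Background on Riemann Surfaces}\label{sec:riemann}

We fix a connected open Riemann surface $\Ncal$, a homomorphism $\pgot=(\pgot_1,\pgot_2,\pgot_3):H_1(\Ncal,\Z)\to\R^3$, and a Riemannian metric on $\Ncal$. The $C^1$ norm on a compact set $K$ is written $\|\cdot\|_{1,K}$, and $\Ocal(\Ncal)$ is the space of holomorphic functions.

A \emph{region} is a compact connected smoothly bounded domain $M\subset\Ncal$. Its interior is $M^\circ$. A compact set is \emph{Runge} if its complement has no relatively compact component. Runge regions with real analytic boundary exhaust $\Ncal$. A \emph{graph} in $\Ncal$ is finite, embedded and piecewise smooth. An \emph{admissible set} is a Runge compact set $S=A\cup\Gamma$, where $A$ is a finite union of disjoint regions and $\Gamma$ is a graph meeting $A$ in a finite set.

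\begin{theorem}\label{th:classical}
Let $S=A\cup\Gamma$ be admissible, $E\subset A^\circ$ finite, and $m\in\mathbb N$.
\begin{enumerate}[\rm(a)]
\item Every continuous $f:S\to\C$ which is holomorphic on $A^\circ$ is a uniform limit on $S$ of functions in $\Ocal(\Ncal)$ with the same $m$-jets as $f$ on $E$. If $f$ has no zeros, these functions can be chosen without zeros.
\item One can prescribe the periods of a holomorphic $1$-form on $\Ncal$, the divisor of a meromorphic $1$-form, or the principal parts of a meromorphic function. Moreover, $H^1(W,\Ocal^*)=0$ for every open set $W\subset\Ncal$.
\item If $A$ is Runge and $f$ is holomorphic and without critical points near $A$, then $f$ is a uniform limit on $A$ of functions in $\Ocal(\Ncal)$ without critical points and with the same $m$-jets as $f$ on $E$.
\end{enumerate}
\end{theorem}

Part (a) is the Bishop--Mergelyan theorem for maps into $\C$ and $\C\setminus\{0\}$; see \cite[Chapter 1]{AFL2}. For (b) see \cite[Chapter 3]{Fr}. Part (c) is a case of \cite[Theorem 2.1]{Fo}.

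\section{Weierstrass Representation and Minimal Surfaces with Tips}\label{sec:wei}

From now on we identify $\R^3$ with $\C\times\R$ and write $X=(Z,h)$; subscripts on $X$ will index sequences. We fix $u$ as in Theorem I and put
\[
\Psi(z,t)=t+u(z),\qquad\text{so that}\quad \Psi\circ X\ge h.
\]
The Weierstrass data of a conformal minimal immersion $X$ are the holomorphic $1$-forms $\eta=\partial Z$, $\eta^*=\partial\overline Z$ and $\phi=\partial h$. They satisfy
\[
\eta\eta^*=-\phi^2,\qquad dZ=\eta+\overline{\eta^*},
\]
and $\eta,\eta^*$ have no common zeros. If $X$ is nonflat, then $\eta$ and $\eta^*$ are linearly independent over $\C$ on every arc. As in \cite{AL}, $X$ \emph{has flux $\pgot$} if $\int_\gamma\partial X=i\pgot(\gamma)$ for all loops $\gamma$ in its domain. This means that $\int_\gamma\phi=i\pgot_3(\gamma)$, in which case we say that $h$ has flux $\pgot_3$, and that
\begin{equation}\label{eq:periods}
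\int_\gamma(\eta,\eta^*)=i\big(\pgot_1(\gamma)+i\pgot_2(\gamma),\ \pgot_1(\gamma)-i\pgot_2(\gamma)\big).
\end{equation}
Conversely, let $h$ be a nonconstant harmonic function with flux $\pgot_3$, let $\phi=\partial h$, and let $\eta\not\equiv0$ be a holomorphic $1$-form with
\begin{equation}\label{eq:zeros}
\ord_x\eta=2\ord_x\phi\quad\text{at every zero $x$ of $\eta$.}
\end{equation}
Then $\eta^*:=-\phi^2/\eta$ is holomorphic and shares no zero with $\eta$. If \eqref{eq:periods} holds, then $\big(\int(\eta+\overline{\eta^*}),h\big)$ is a well defined conformal minimal immersion with flux $\pgot$.

\begin{definition}
Let $M$ be a region, $p\in\partial M$, and $h$ a harmonic function on a punctured neighborhood of $p$. We say that $h$ has a \emph{tip} at $p$, with \emph{parameter} $\zeta$, if $\zeta$ is meromorphic near $p$ with a simple pole at $p$, the function $h+\re\zeta$ extends harmonically across $p$, and $d(1/\zeta)$ takes the inner normal of $M$ at $p$ to a positive number.
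\end{definition}

In the coordinate $1/\zeta$, the curve $\{\re\zeta=s\}$ is the circle or line tangent to $\partial M$ at $p$ with signed curvature $2s$. Let $2\sigma$ be the curvature of $\partial M$ at $p$. For each $\epsilon>0$ we then have, in a small punctured neighborhood of $p$,
\[
\{\re\zeta\ge\sigma+\epsilon\}\subset M^\circ,\qquad M\subset\{\re\zeta>\sigma-\epsilon\}.
\]
So $\re\zeta$ is bounded below on $M$ near $p$, the function $h$ has a finite limit $h_M(p)$ at $p$ along $\partial M$, and
\begin{equation}\label{eq:outside}
\liminf_{x\to p,\ x\notin M^\circ}h(x)=h_M(p).
\end{equation}
If $M\subset V$ are regions with $p\in\partial M\cap\partial V$, they have the same inner normal at $p$, and so a tip for one is a tip for the other.

Put $\lambda_0=1+1/a$, fix $\beta\in(\alpha,1)$, and define on $\C\setminus(-\infty,0]$ the model function
\[
\Phi(\zeta)=\zeta e^{\zeta/a}\quad\text{in case (log)},\qquad
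\Phi(\zeta)=\zeta+\zeta^\beta\quad\text{in case (lin)}.
\]
Note that $\Phi'(\zeta)\ne0$ if $\re\zeta>0$ or if $|\zeta|$ is large.

\begin{definition}
Let $A$ be a finite union of disjoint regions and $P\subset\partial A$ a finite set, possibly empty. We denote by $\Mcal(A,P)$ the set of conformal minimal immersions $X=(Z,h)$ of neighborhoods of $A\setminus P$ with the following properties. The function $h$ is nonconstant on each component of $A$, it extends to a function with a tip at each $p\in P$, and on $A$ near $p$
\begin{equation}\label{eq:model}
\eta=\lambda\,k\,\Phi'(\zeta)\,d\zeta .
\end{equation}
Here $\zeta$ is a parameter of the tip, $\lambda\ge\lambda_0$ is a constant depending on $p$, and $k$ is holomorphic near $p$ with $k(p)=1$ and $dk(p)=0$.

For $X_n,X\in\Mcal(A,P)$ we write $X_n\Rightarrow X$ if
\begin{itemize}
\item $X_n\to X$ uniformly on compact subsets of $A\setminus P$;
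\item on a fixed neighborhood of $A$, the functions $h_n-h$ extend harmonically and tend uniformly to $0$, and the functions $\eta_n/\eta$ extend holomorphically and tend uniformly to $1$;
\item $\eta_n/\eta-1$ has vanishing $1$-jet on $P$.
\end{itemize}
\end{definition}

By \eqref{eq:model}, $\eta$ has finitely many zeros in $A\setminus P$. The convergence $X_n\Rightarrow X$ implies $C^1$ convergence on compact subsets of $A^\circ$, so nonflatness passes to $X_n$ for large $n$. It does not make $X_n-X$ bounded near $P$, but the following substitute is enough.

\begin{lemma}\label{lem:stable}
If $X_n\Rightarrow X$ in $\Mcal(A,P)$, then $\Psi(X(x))\to+\infty$ and $\Psi(X_n(x))\to+\infty$, uniformly in $n$, as $x\in A\setminus P$ tends to $P$. Consequently, if $B\subset A$ is closed and $\Psi\circ X>c$ on $B\setminus P$, then $\Psi\circ X_n>c$ on $B\setminus P$ for large $n$.
\end{lemma}

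\begin{proof}
Include $X$ in the sequence. Fix $p\in P$, with $\zeta$ and $\lambda$ as in \eqref{eq:model}. For some $T>0$ and all large $R$, the part of $A\setminus\{p\}$ near $p$ lies in the simply connected set
\[
E=\{\re\zeta\ge-T,\ |\zeta|\ge R\}.
\]
On $E$ we have, with constants independent of $n$,
\[
h_n=-\re\zeta+O(1),\qquad \phi_n=-\tfrac12\big(1+O(\zeta^{-2})\big)d\zeta,
\]
\[
\eta_n=\lambda\big(1+O(\zeta^{-2})\big)\Phi'(\zeta)\,d\zeta,\qquad
\eta_n^*=-\frac{1+O(\zeta^{-2})}{4\lambda\Phi'(\zeta)}\,d\zeta .
\]
Extend $Z_n$ to $E$ by integration. The $Z_n$ are uniformly bounded on the arc $E\cap\{|\zeta|=R\}$, since their differentials are and they converge at a point of it. We integrate along the segment from $R\zeta/|\zeta|$ to $\zeta$, which lies in $E$.

\emph{Case} (log). Here $\Phi'(s)=(1+s/a)e^{s/a}$, and $-T\le\re s\le\re\zeta+T$ on the segment. Hence
\begin{equation}\label{eq:logest}
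\int\eta_n=\lambda\zeta e^{\zeta/a}+O\big(|e^{\zeta/a}|\log|\zeta|\big),\qquad \int\eta_n^*=O(\log|\zeta|).
\end{equation}
As $|e^{\zeta/a}|\ge e^{-T/a}$, we get $|Z_n|\ge\frac\lambda2|\zeta|e^{\re\zeta/a}$ for large $|\zeta|$. Thus $\Psi\circ X_n\ge a\log|\zeta|-O(1)$.

\emph{Case} (lin). Now $1/\Phi'(s)=1-\beta s^{\beta-1}+O(|s|^{2\beta-2})$, and so
\[
Z_n=\lambda(\zeta+\zeta^\beta)-\frac1{4\lambda}\overline{(\zeta-\zeta^\beta)}+o(|\zeta|^\beta).
\]
In particular $|\im Z_n|^\alpha=o(|\zeta|^\beta)$. Therefore
\[
\Psi\circ X_n\ge\Big(a\big(\lambda-\tfrac1{4\lambda}\big)-1\Big)\re\zeta+a\big(\lambda+\tfrac1{4\lambda}\big)\re(\zeta^\beta)-o(|\zeta|^\beta).
\]
The first coefficient is positive because $\lambda\ge\lambda_0$, so the first term is bounded below on $E$. Also $\re(\zeta^\beta)\ge(\cos(\beta\pi/2)-o(1))|\zeta|^\beta$ on $E$. This proves the first assertion. The second follows from it and from uniform convergence away from $P$.
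\end{proof}

On a disc, any height function with tips can be completed to a surface on which $\Psi$ is as large as we wish.

\begin{lemma}\label{lem:disc}
Let $D$ be a simply connected region and $Q\subset\partial D$ a finite set. Let $h$ be nonconstant and harmonic near $D\setminus Q$, with a tip at each point of $Q$. For every $c\in\R$ there is $X=(Z,h)\in\Mcal(D,Q)$ with $\Psi\circ X>c$ on $D\setminus Q$.
\end{lemma}

\begin{proof}
Let $\zeta_q$ be a parameter at $q\in Q$. Take a meromorphic $1$-form $\omega$ without zeros, with double poles on $Q$ and no other poles. By prescribing the $1$-jets of $\kappa\in\Ocal(\Ncal)$ on $Q$, we make $e^\kappa\omega-d\zeta_q$ holomorphic at each $q$. Then $e^\kappa\omega$ has no residues, so it has a meromorphic primitive $\zeta$ near $D$. This function is a parameter at every tip, and $h+\re\zeta$ is bounded on $D\setminus Q$. After adding a constant, $\re\zeta\ge1$ on $D\setminus Q$.

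The function $F=\Phi(\zeta)$ has no critical points on $D\setminus Q$. Let $G$ be a primitive of $-(\partial h)^2/dF$. For $\lambda\ge\lambda_0$ and $t\ge0$,
\[
X_{\lambda,t}=\big(\lambda F+\overline G/\lambda+t,\ h\big)\in\Mcal(D,Q).
\]

In case (log), $|F|\ge|\zeta|\ge1$, while $G=O(\log|\zeta|)$ at $Q$ by \eqref{eq:logest}. So $|G|\le C|F|$ on $D\setminus Q$ for some $C$. Since $a\log|F|\ge\re\zeta$, for large $\lambda$ we have
\[
\Psi\circ X_{\lambda,0}\ge h+\re\zeta+a\log(\lambda-C/\lambda)>c .
\]

In case (lin), $\{\Psi\circ X_{\lambda_0,0}\le c\}$ is a compact subset of $D\setminus Q$ by Lemma \ref{lem:stable}. The function $\Psi\circ X_{\lambda_0,t}$ is nondecreasing in $t$, and tends to $+\infty$ uniformly on that set as $t\to\infty$. It suffices to take $t$ large.
\end{proof}

\section{The Approximation Lemmas}\label{sec:approx}

We begin with two lemmas on periods. Both are forms of standard arguments; compare \cite[Section 4]{AL} and \cite[Chapter 3]{AFL2}. They rest on the following remark. If $\eta,\eta^*$ are continuous and linearly independent $1$-forms along an arc $I$, then
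\begin{equation}\label{eq:onto}
\rho\longmapsto\int_I(\rho\eta,-\rho\eta^*)
\end{equation}
maps the continuous complex functions supported in the interior of $I$ onto $\C^2$. Indeed, a linear form annihilating the image would give a linear relation between $\eta$ and $\eta^*$.

\begin{lemma}\label{lem:period}
Let $C\subset\Ncal$ be a connected Runge graph and $P\subset\Ncal\setminus C$ a finite set. Let $(\eta_n,\eta_n^*)$ be pairs of continuous $1$-forms along $C$ converging uniformly to a pair $(\eta,\eta^*)$ which is linearly independent on every edge. Then there are $\kappa_n\in\Ocal(\Ncal)$, tending to $0$ locally uniformly and with vanishing $1$-jets on $P$, such that $(e^{\kappa_n}\eta_n,e^{-\kappa_n}\eta_n^*)$ has the same periods on $C$ as $(\eta,\eta^*)$ for large $n$.
\end{lemma}

\begin{proof}
The edges $I_1,\dots,I_l$ outside a spanning tree determine a basis $C_1,\dots,C_l$ of cycles, and $I_j$ occurs only in $C_j$. By \eqref{eq:onto} there are continuous functions $\rho_1,\dots,\rho_{2l}$ on $C$, two supported in each $I_j$, for which
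\[
\mathcal P(s)=\Big(\int_{C_j}\big(e^{\sum s_i\rho_i}\eta,\ e^{-\sum s_i\rho_i}\eta^*\big)\Big)_{j=1,\dots,l},\qquad s\in\C^{2l},
\]
has invertible differential at $0$. Extend the $\rho_i$ by zero to small discs around the points of $P$. By Theorem \ref{th:classical}(a) we may assume that $\rho_i\in\Ocal(\Ncal)$, with vanishing $1$-jets on $P$. The holomorphic maps $\mathcal P_n$ defined in the same way from $(\eta_n,\eta_n^*)$ converge to $\mathcal P$ locally uniformly. So for large $n$ there are $s^n\to0$ with $\mathcal P_n(s^n)=\mathcal P(0)$. Put $\kappa_n=\sum_i s^n_i\rho_i$.
\end{proof}

\begin{lemma}\label{lem:arc}
Let $\eta,\phi$ be continuous $1$-forms along an arc $I$, where $\eta$ has no zeros and $\phi$ has finitely many. Suppose that $\eta$ and $\phi^2/\eta$ are linearly independent on a closed subarc $I_0\ne I$. Then $\eta$ can be modified away from the endpoints of $I$, remaining continuous and without zeros, so that $\int_I(\eta,-\phi^2/\eta)$ is any given point of $\C^2$.
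\end{lemma}

\begin{proof}
By \eqref{eq:onto} and the inverse function theorem, modifications $e^\rho\eta$ with $\rho$ supported in $I_0$ change the integral by any vector in a fixed neighborhood of $0$. It is therefore enough to produce a dense set of changes by modifications outside $I_0$.

Write $\eta=g(t)\,dt$ and $-\phi^2=b(t)\,dt^2$. Take interior points $t_1\ne t_2$ of $I\setminus I_0$ with $b(t_2)\neq0$, and let $w_1,w_2\in\C\setminus\{0\}$. Replace $g$ by $w_1/\epsilon$ on $[t_1,t_1+\epsilon]$ and by $\epsilon b(t_2)/w_2$ on $[t_2,t_2+\epsilon]$. The integral changes by $(w_1,w_2)+o(1)$ as $\epsilon\to0$. For fixed $\epsilon$, the four jumps can be bridged by paths in $\C\setminus\{0\}$ over arbitrarily short intervals, with arbitrarily small further error.
\end{proof}

Next we show that small changes of the height function can be matched by the horizontal component.

\begin{lemma}\label{lem:height}
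Let $M$ be a Runge region, and let $X=(Z,h)\in\Mcal(M,P)$ be nonflat with flux $\pgot$. Let $v_n$ be real harmonic functions tending uniformly to $0$ on a fixed neighborhood of $M$. Assume that $\partial v_n$ is exact on $M$ and vanishes to higher order than $\phi$ at each zero of $\eta$ in $M\setminus P$. Then for large $n$ there are $X_n=(Z_n,h+v_n)\in\Mcal(M,P)$ with flux $\pgot$ such that $X_n\Rightarrow X$.
\end{lemma}

\begin{proof}
The forms $\eta$ and $\phi_n=\phi+\partial v_n$ satisfy \eqref{eq:zeros}. Moreover $-\phi_n^2/\eta\to\eta^*$ locally uniformly on $M\setminus P$; near the zeros of $\eta$ this follows from the maximum principle. Apply Lemma \ref{lem:period} to the pairs $(\eta,-\phi_n^2/\eta)$, on a graph in $M^\circ$ which is a deformation retract of $M$. The data $(e^{\kappa_n}\eta,h+v_n)$ then satisfy \eqref{eq:periods}, \eqref{eq:zeros} and \eqref{eq:model}. Integrate them so that $Z_n=Z$ at a fixed point of $M^\circ$.
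\end{proof}

Whenever we extend a function or a form from a region to arcs attached to it, the extension is understood to agree with the given one on a neighborhood of the region. Arcs are smooth and are attached transversally.

\begin{corollary}\label{co:height}
Let $M$ and $X$ be as in Lemma \ref{lem:height}. Let $M\cup\Gamma$ be admissible, where $\Gamma$ consists of disjoint arcs missing $P$, and extend $h$ continuously to $\Gamma$. Then there are $X_n=(Z_n,h_n)\in\Mcal(M,P)$ with flux $\pgot$ such that $X_n\Rightarrow X$, each $h_n$ is harmonic on $\Ncal\setminus P$ with flux $\pgot_3$, and $h_n\to h$ uniformly on $\Gamma$.
\end{corollary}

\begin{proof}
By Theorem \ref{th:classical}(b) there is a harmonic function $h_0$ on $\Ncal\setminus P$, with flux $\pgot_3$, such that $h-h_0$ is harmonic across $P$. Then $h-h_0=\re f$, where $f$ is holomorphic on a slightly larger region and continuous on its union with $\Gamma$. Approximate $f$ on that union by $f_n\in\Ocal(\Ncal)$, interpolating to high order at the zeros of $\eta$. Put $h_n=h_0+\re f_n$ and apply Lemma \ref{lem:height} to $v_n=h_n-h$.
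\end{proof}

In the main lemma of this section the height is fixed and the horizontal component is extended. We consider admissible sets of the form
\begin{equation}\label{eq:S}
S=A\cup\Gamma,\qquad A=M\cup D_1\cup\dots\cup D_m,\quad m\ge0.
\end{equation}
Here $M,D_1,\dots,D_m$ are disjoint regions and each $D_j$ is a disc. The set $\Gamma$ consists of disjoint arcs which start on $\partial M$ and end on $\partial A$, and exactly one of them ends on each $D_j$.

\begin{lemma}[The Approximation Lemma]\label{lem:approx}
Let $S$ be as in \eqref{eq:S}, and let $V\supset S$ be a region such that $H_1(S,\Z)\to H_1(V,\Z)$ is an isomorphism. Let $P\subset(\partial A\cap\partial V)\setminus\Gamma$ be finite. Let $X=(Z,h)\in\Mcal(A,P)$ have flux $\pgot$ and be nonflat on $M$. Suppose that $h$ extends harmonically, with flux $\pgot_3$, to a neighborhood of $V\setminus P$.

Then there are $X_n=(Z_n,h)\in\Mcal(V,P)$ with flux $\pgot$ such that $X_n|_A\Rightarrow X$.
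\end{lemma}

\begin{proof}
After moving the arcs slightly, $\eta$ does not vanish at their endpoints. Extend $\eta$ to a continuous $(1,0)$-form without zeros along $\Gamma$, and put $\eta^*=-\phi^2/\eta$. The two forms are linearly independent on any subarc near $M$. So Lemma \ref{lem:arc}, applied to each arc with short end segments removed, lets us arrange that
\begin{itemize}
\item \eqref{eq:periods} holds for all loops in $S\setminus P$, and
\item along the arc from $M$ to $D_j$, the integral of $\eta+\overline{\eta^*}$ is the difference of the values of $Z$ at the endpoints.
\end{itemize}

We now factor out the singularities of $\eta$. For $p\in P$ let $\zeta$ be as in \eqref{eq:model}. Consider the disc $U_p=\{|1/\zeta|<1/R\}$ and the slit $\Sigma_p=\{1/\zeta\in[-1/R,0]\}$. For large $R$ the closed discs are disjoint from each other, from $\Gamma$, and from the zeros of $\eta$ in $A\setminus P$. Also $\Sigma_p\cap V=\{p\}$, and \eqref{eq:model} extends $\eta$ holomorphically and without zeros to $U_p\setminus\Sigma_p$.

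Put $U_0=\Ncal\setminus\bigcup_p\Sigma_p$. Let $\omega$ be a holomorphic $1$-form on $\Ncal$ whose divisor is that of $\eta$ on $A\setminus P$. The functions $\eta/\omega$ on the sets $U_0\cap U_p$ form a multiplicative cocycle for the cover $\{U_0\}\cup\{U_p\}_{p\in P}$ of an open subset of $\Ncal$. By Theorem \ref{th:classical}(b), there are zero-free holomorphic functions $g_0$ on $U_0$ and $g_p$ on $U_p$ with $\eta/\omega=g_0g_p$ on $U_0\cap U_p$. The function
\[
f=\frac{\eta}{g_0\omega}
\]
equals $g_p$ near $p$. It is therefore holomorphic on a neighborhood of the whole of $A$, continuous on $\Gamma$, and without zeros.

By Theorem \ref{th:classical}(a), there are zero-free $f_n\in\Ocal(\Ncal)$, with the $1$-jets of $f$ on $P$, which converge to $f$ uniformly on $\Gamma$ and on a fixed neighborhood of $A$. Choose a graph in $M^\circ$ which is a deformation retract of $M$. Add to it the arcs of $\Gamma$ having both ends on $M$, prolonged inside $M^\circ$ until they reach it. The resulting graph $C$ is Runge and carries $H_1(V\setminus P,\Z)$. We may take each edge to contain an arc in $M^\circ$, where $\eta$ and $\eta^*$ are linearly independent. Lemma \ref{lem:period} then gives $\kappa_n\to0$ such that
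\[
\eta_n=e^{\kappa_n}f_ng_0\omega,\qquad \eta_n^*=-\phi^2/\eta_n
\]
satisfy \eqref{eq:periods} on $V\setminus P$.

These forms satisfy \eqref{eq:zeros}, since $\eta_n$ has the divisor of $\omega$. They satisfy \eqref{eq:model}, since $\eta_n=e^{\kappa_n}(f_n/f)\eta$ on $U_p\setminus\Sigma_p$. Fix $x_0\in M^\circ$ and set $Z_n=Z(x_0)+\int_{x_0}(\eta_n+\overline{\eta_n^*})$. As $(\eta_n,\eta_n^*)\to(\eta,\eta^*)$ locally uniformly on $S\setminus P$, our choice of the integrals along the arcs gives $Z_n\to Z$ locally uniformly on $A\setminus P$.
\end{proof}

The last lemma will carry tips to the boundary of a larger region. It is a version of the exposing theorem of Forstneri\v c and Wold \cite{FW}; see also \cite{DFW}. We include a proof because several points must touch the outer boundary at once. We call a region $V$ a \emph{collar extension} of a region $M\subset V^\circ$ if $V\setminus M^\circ$ consists of annuli, each bounded by a component of $\partial M$ and a component of $\partial V$.

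\begin{lemma}\label{lem:expose}
Let $V$ be a collar extension of $M$ and let $P\subset\partial M$ be finite. For small $\delta>0$ there are injective holomorphic maps $\varphi_\delta$, from neighborhoods of $M$ into $\Ncal$, such that $\varphi_\delta(P)\subset\partial V$, $\varphi_\delta(M\setminus P)\subset V^\circ$, and $\varphi_\delta\to\mathrm{id}$ uniformly on compact subsets of $M\setminus P$ as $\delta\to0$.
\end{lemma}

\begin{proof}
Join the points $p\in P$ to points $p'\in\partial V$ by disjoint analytic arcs $\gamma_p$, orthogonal to both boundaries and otherwise contained in $V^\circ\setminus M$. Each arc lies in a disc with a holomorphic coordinate taking it to $[0,1]$, with $p$ going to $0$. Apply Theorem \ref{th:classical}(c) to these coordinates, interpolating their $1$-jets at $p$ and $p'$. After a small change of the arcs, all the coordinates are restrictions of one function $z\in\Ocal(\Ncal)$ without critical points. By orthogonality, there is $C_0>0$ such that
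\begin{equation}\label{eq:parab}
\begin{aligned}
&M\subset\{\re z\le C_0|z|^2\}&&\text{near }p,\\
&\{1-\re z>C_0(\im z)^2\}\subset V^\circ&&\text{near }p'.
\end{aligned}
\end{equation}

Let $g$ be meromorphic on $\Ncal$, with principal part $1/z$ at each $p\in P$ and no other poles. By \eqref{eq:parab}, after subtracting a constant we have $\re g\le-1$ on $M\setminus P$. So $f=1/g$ is holomorphic near $M$, $|f|\le1$ on $M$, $\re f<0$ on $M\setminus P$, and $z=f+O(f^2)$ at each $p$. Put
\[
\tau=e^{-1/\delta},\qquad t_\delta=-\delta\log(\tau-f)=1-\delta\log(1-f/\tau).
\]
The function $t_\delta$ is holomorphic near $M$ and equals $1$ on $P$. It tends to $0$ locally uniformly on the open set $\{\re f<0\}$. On $M$ it satisfies $|\im t_\delta|\le\pi\delta/2$ and $-\delta\log2\le\re t_\delta\le1$.

Let $\varphi_\delta(x)$ be the point reached from $x$ by the flow of $\partial/\partial z$ in complex time $t_\delta(x)$. For small $\delta$ this is defined near $M$: away from $P$ the time is small, and near $p$ the flow stays in the coordinate disc around $\gamma_p$, where $w:=z\circ\varphi_\delta=z+t_\delta$. We have $\varphi_\delta(p)=p'$, and $\varphi_\delta\to\mathrm{id}$ in $C^1$ near each point of $M\setminus P$. Furthermore,
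\begin{equation}\label{eq:cluster}
\text{if $\delta_n\to0$ and $M\ni x_n\to p\in P$, then $\varphi_{\delta_n}(x_n)$ clusters only on $\gamma_p$.}
\end{equation}

Use $f$ as a coordinate at $p$. For small $\rho>0$, the half disc $H=\{|f|\le\rho,\ \re f\le0\}$ contains the part of $M$ near $p$, and on $H$
\[
\re\frac{dw}{df}=\re\frac{dz}{df}+\re\frac{\delta}{\tau-f}>0 .
\]
Since $H$ is convex, $w$ is injective on $H$. So every point of $M$ has a neighborhood in $M$ on which $\varphi_\delta$ is an injective immersion for all small $\delta$. Suppose that $\varphi_{\delta_n}(x_n)=\varphi_{\delta_n}(y_n)$ with $x_n\ne y_n$ in $M$ and $\delta_n\to0$. We may assume that both sequences converge. Their limits agree by \eqref{eq:cluster}, because the arcs are disjoint and $\gamma_p\cap M=\{p\}$. This is a contradiction. Hence, for small $\delta$, the map $\varphi_\delta$ is an injective immersion on $M$, and thus on a neighborhood of $M$.

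It remains to see that $\varphi_\delta(M\setminus P)\subset V^\circ$. On $H$ write $\log(1-f/\tau)=\ell+i\vartheta$. From $\re(1-f/\tau)\ge1$ we get $\ell\ge-\log\cos\vartheta\ge\vartheta^2/2$. By concavity of the logarithm,
\[
\ell\ge\frac12\log\Big(1+\frac{|f|^2}{\tau^2}\Big)\ge\frac{|f|^2}{2\rho^2}\log\Big(1+\frac{\rho^2}{\tau^2}\Big)\ge\frac{|f|^2}{2\rho^2\delta}
\]
as soon as $\delta|\log\rho|\le1/2$. So there is $C_1$, independent of $\rho$ and $\delta$, such that
\[
1-\re w-C_0(\im w)^2\ge\delta\ell-C_1\big(|f|^2+\delta^2\vartheta^2\big)\ge\delta\ell\,\big(1-2C_1\rho^2-2C_1\delta\big).
\]
Fix $\rho$ small. For small $\delta$ the right side is positive on $H\setminus\{p\}$. If there were $\delta_n\to0$ and $x_n\in M\setminus P$ with $\varphi_{\delta_n}(x_n)\notin V^\circ$, then along a subsequence $x_n\to p\in P$, and $\varphi_{\delta_n}(x_n)\to p'$ by \eqref{eq:cluster}. This contradicts the last inequality and \eqref{eq:parab}.
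\end{proof}

\section{Properness and Conformal Structure above a Graph}\label{sec:main}

The following lemma is the inductive step in the proof of Theorem I. It enlarges the domain and lifts the boundary, while keeping a lower bound for $\Psi$ on everything that is added.

\begin{lemma}\label{lem:main}
Let $M$ be a Runge region, let $X=(Z,h)\in\Mcal(M,P)$ be nonflat with flux $\pgot$, and let $K\subset M^\circ$ be a region. Suppose that, for some $c\in\R$,
\begin{equation}\label{eq:hyp}
\inf_{\partial M\setminus P}h>c\qquad\text{and}\qquad\Psi\circ X>c\ \text{ on } M\setminus(K^\circ\cup P).
\end{equation}
Let $L\supset M$ be compact, $c'>c$ and $\epsilon>0$. Then there are a Runge region $M'$ containing $L$ in its interior, a finite set $P'\subset\partial M'$, and a nonflat $X'=(Z',h')\in\Mcal(M',P')$ with flux $\pgot$ such that
\begin{enumerate}[\rm(1)]
\item $\|X'-X\|_{1,K}<\epsilon$,
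\item $\inf_{\partial M'\setminus P'}h'>c'$,
\item $\Psi\circ X'>c$ on $M'\setminus(K^\circ\cup P')$.
\end{enumerate}
\end{lemma}

By Lemma \ref{lem:stable}, if $X_n\Rightarrow X$ then $X_n$ satisfies \eqref{eq:hyp} for large $n$. In proving Lemma \ref{lem:main} we may therefore replace $X$, finitely many times, by such an approximation with flux $\pgot$. We treat first the case in which the topology does not change.

\begin{lemma}\label{lem:collar}
Lemma \ref{lem:main} holds if $L\subset V^\circ$ for some collar extension $V$ of $M$ with real analytic boundary.
\end{lemma}

\subsection{Proof of Lemma \ref{lem:collar}}

There are three steps. We move the existing tips to $\partial V$, we raise the height on the rest of $\partial V$ at the cost of new tips, and we construct the horizontal component.

\medskip
\noindent{\bf First step.} Choose a region $M^+\supset M$, of which $V$ is still a collar extension, such that $P\subset\partial M^+$ and $h_{M^+}(p)>c'+2$ for all $p\in P$. This only requires bending the boundary outwards at $p$ with sufficiently large curvature, which can be done in an arbitrarily small neighborhood of $p$. Apply Lemma \ref{lem:expose} to $M^+$, $P$ and $V$, and let $\varphi=\varphi_\delta$ with $\delta$ small.

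Let $M^-\subset M^\circ$ be a slightly shrunken copy of $M$ containing $K$ in its interior. The map $\varphi$ is $C^1$ close to the identity on $M^-$. Hence $V$ is a collar extension of $\varphi(M^-)$, and each of the annuli between them contains one component of $\partial\varphi(M)$ as an essential Jordan curve. So $\varphi(M)$ is Runge and carries the homology of $V$. The immersion $X\circ\varphi^{-1}\in\Mcal(\varphi(M),\varphi(P))$ has flux $\pgot$ and is $C^1$ close to $X$ on $K$.

By \eqref{eq:hyp} and Lemma \ref{lem:stable}, the set $\{x\in M\setminus P:\Psi(X(x))\le c\}$ is a compact subset of $K^\circ$, so $\varphi$ maps it into $K^\circ$. Thus $X\circ\varphi^{-1}$ also satisfies \eqref{eq:hyp}. We rename $\varphi(M)$, $\varphi(P)$ and $X\circ\varphi^{-1}$ as $M$, $P$ and $X$, and leave $K$, $L$ and $V$ unchanged. Since $\partial V$ misses the interior of $\varphi(M^+)$, formula \eqref{eq:outside} shows that now
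\begin{equation}\label{eq:step1}
M\subset V,\qquad M\cap\partial V=P,\qquad h_V(p)>c'+2\quad\text{for all }p\in P.
\end{equation}

Join each component of $\partial M$ to the corresponding component of $\partial V$ by an arc which misses $P$ and whose interior lies in $V^\circ\setminus M$. Let $\Gamma_0$ be the union of these arcs, and let $S_0=M\cup\Gamma_0$. This set is admissible. The points of $P$ and the arcs cut the space between $\partial M$ and $\partial V$ into Jordan domains, each having one side on $\partial V$. That is,
\begin{equation}\label{eq:halfplanes}
\text{each component of $V\setminus S_0$ is homeomorphic to a closed half plane.}
\end{equation}
Extend $h$ continuously to $\Gamma_0$ so that
\begin{equation}\label{eq:arcs}
h>c\ \text{ on }\Gamma_0,\qquad h>c'+2\ \text{ on }\Gamma_0\cap\partial V.
\end{equation}
By Corollary \ref{co:height}, we may assume that $h$ is harmonic on $\Ncal\setminus P$ with flux $\pgot_3$, and that \eqref{eq:hyp}, \eqref{eq:step1} and \eqref{eq:arcs} still hold.

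\medskip
\noindent{\bf Second step.} By \eqref{eq:step1} and \eqref{eq:arcs}, the set $\{x\in\partial V\setminus P:h(x)\le c'+2\}$ is compact and misses $S_0$. Enclose it in the relative interior of a finite union $J\subset\partial V\setminus S_0$ of disjoint closed arcs. Let $\partial J$ be the set of their endpoints, and take $\mu>0$ with $h+\mu>c'+2$ on $J$.

Let $\mathcal K(x,q)$ be the Poisson kernel of $V$ with respect to arc length. We subtract from a Poisson integral its own Riemann sums, as in the classical approximation of bounded holomorphic functions by inner functions:
\[
v_n=\mu\int_J\mathcal K(\cdot,q)\,ds(q)-\mu\sum_{q\in Q_n}b_{n,q}\,\mathcal K(\cdot,q).
\]
Here $Q_n$ is the set of midpoints of a partition of $J$ of mesh less than $1/n$, and the $b_{n,q}>0$ are the lengths of its intervals.

The functions $v_n$ tend to $0$ uniformly on compact subsets of $V\setminus J$. They equal $0$ on $\partial V\setminus J$ and $\mu$ on $J\setminus(Q_n\cup\partial J)$. By Schwarz reflection, $v_n$ is harmonic near $V\setminus(Q_n\cup\partial J)$, and $v_n\to0$ uniformly on a fixed neighborhood of $S_0$. In a coordinate $z$ centered at $q\in\partial V$ in which $V=\{\re z\ge0\}$, the kernel $\mathcal K(\cdot,q)$ is a positive multiple of $\re(1/z)$ plus a harmonic function. So $v_n$ has a tip at each point of $Q_n$.

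To a real harmonic function $v$ near $M$, assign the periods of $\partial v$ on $M$ and the jets of $\partial v$, of a fixed large order, at the zeros of $\eta$ in $M\setminus P$. This is a real linear map with finite dimensional image. By Theorem \ref{th:classical}(a) and (b), the whole image is attained by harmonic functions on $\Ncal$. A linear right inverse therefore gives harmonic functions $r_n$ on $\Ncal$, tending to $0$ locally uniformly, such that $v_n-r_n$ satisfies the hypotheses of Lemma \ref{lem:height}.

Fix $n$ large, and put $Q=Q_n$, $P'=P\cup Q$ and $h'=h+v_n-r_n$. Then $|r_n|<1/2$ on $V$, and $h'>c$ on $\Gamma_0$. The function $h'$ has flux $\pgot_3$ on $V$ and a tip at each point of $P'$. Lemma \ref{lem:height} provides a nonflat $Y\in\Mcal(M,P)$, with height $h'$ and flux $\pgot$, which satisfies \eqref{eq:hyp} and is as close to $X$ on $K$ as we wish.

By the choice of $J$ and $\mu$, we have $h'>c'+1$ on $\partial V\setminus(P'\cup\partial J)$. The same holds in $V^\circ$ near each $e\in\partial J$. Indeed, $h(e)>c'+2$, the integral in $v_n$ is nonnegative, and the finite sum tends to $0$ at $e$. Push $\partial V$ slightly inwards near $\partial J$, away from $L\cup S_0\cup Q$. We obtain a Runge region $M'$ containing $L$ in its interior, with $P'\subset\partial M'$, such that $h'$ is harmonic near $M'\setminus P'$ and (2) holds. Property \eqref{eq:halfplanes} remains true with $M'$ in place of $V$.

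\medskip
\noindent{\bf Third step.} Consider the set
\[
B=Q\cup\{x\in M'\setminus(M\cup Q):h'(x)\le c\}.
\]
It misses $\Gamma_0$. Since $\inf_{\partial M\setminus P}h'>c$, it does not accumulate on $\partial M\setminus P$, and by \eqref{eq:outside} it does not accumulate on $P$. So $B$ is a compact subset of $M'\setminus S_0$.

By \eqref{eq:halfplanes}, $B$ is contained in a union $D=D_1\cup\dots\cup D_m$ of smoothly bounded closed discs lying in distinct components of $M'\setminus S_0$. Necessarily $Q\subset\partial D$. Use Lemma \ref{lem:disc} to define $Y$ on each $D_j$, with height $h'$ and with $\Psi\circ Y>c$. Then $Y\in\Mcal(M\cup D,P')$, and
\[
\Psi\circ Y>c\quad\text{on }(M\cup D)\setminus(K^\circ\cup P').
\]

Join $\partial M\setminus P$ to each $D_j$ by an arc through the interior of the component containing $D_j$. This gives an admissible set of the form \eqref{eq:S} which carries the homology of $M'$. Lemma \ref{lem:approx} yields $X_k=(Z_k,h')\in\Mcal(M',P')$ with flux $\pgot$ and $X_k|_{M\cup D}\Rightarrow Y$. Let $X'=X_k$ with $k$ large.

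Property (1) holds if all the approximations were close enough, and (2) was obtained in the second step. On $M\cup D$, property (3) follows from Lemma \ref{lem:stable}. On the rest of $M'$ we have no information about $Z_k$, but there $\Psi\circ X'\ge h'>c$ because $B\subset D$. This proves Lemma \ref{lem:collar}.

\subsection{Proof of Lemma \ref{lem:main}}

Choose a Runge region $V$ with analytic boundary and $L\subset V^\circ$. Since $M$ is Runge and $V$ is connected, every component of $V\setminus M^\circ$ meets both $\partial M$ and $\partial V$. So there is a finite union $\Gamma\subset V^\circ$ of disjoint arcs, with endpoints in $\partial M\setminus P$ and otherwise disjoint from $M$, such that $V$ is a regular neighborhood of $M\cup\Gamma$. This set is admissible.

Extend $h$ to $\Gamma$ with values greater than $c$. By Corollary \ref{co:height}, we may assume that $h$ is harmonic on $\Ncal\setminus P$ with flux $\pgot_3$, and that $h>c$ on $\Gamma$. Add to $M$ thin bands along $\Gamma$ and round the corners. We get a Runge region $\widehat M$, equal to $M$ near $P$, such that $h>c$ on the closure of $\widehat M\setminus M$ and $V$ is a collar extension of $\widehat M$.

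Lemma \ref{lem:approx}, with $m=0$, gives $X_n=(Z_n,h)\in\Mcal(\widehat M,P)$ with flux $\pgot$ and $X_n|_M\Rightarrow X$. For large $n$, condition \eqref{eq:hyp} holds for $X_n$ on $\widehat M$: use Lemma \ref{lem:stable} on $M$, and $\Psi\circ X_n\ge h$ on the bands. Lemma \ref{lem:collar}, applied to $X_n$, $\widehat M$ and $L\cup\widehat M$, finishes the proof.

\subsection{Main Theorem}

\begin{theorem}\label{th:main}
Let $K\subset\Ncal$ be a Runge region. Let $Y$ be a nonflat conformal minimal immersion of a neighborhood of $K$ into $\{x_3>0\}$, with flux $\pgot$. For every $\epsilon>0$ there is a conformal minimal immersion $X:\Ncal\to\R^3$ with flux $\pgot$ such that $\|X-Y\|_{1,K}<\epsilon$ and $\Psi\circ X$ is positive and proper.
\end{theorem}

\begin{proof}
Let $L_1\subset L_2\subset\cdots$ be an exhaustion of $\Ncal$ by compact sets. Put $K_0=K$, $X_0=Y$ and $P_0=\emptyset$, and let $M_0$ be a collar extension of $K$ in the domain of $Y$. We construct Runge regions $M_n$, regions $K_n\subset M_n^\circ$, and nonflat $X_n=(Z_n,h_n)\in\Mcal(M_n,P_n)$ with flux $\pgot$, such that
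\begin{enumerate}[(a)]
\item \eqref{eq:hyp} holds for $M_n$, $P_n$, $X_n$ and $K_n$, with $c=n$;
\item $K_{n-1}\cup L_n\subset K_n^\circ$ and $\|X_n-X_{n-1}\|_{1,K_{n-1}}<\epsilon_n$, for $n\ge1$;
\item $\Psi\circ X_n>n-1$ on $K_n\setminus K_{n-1}^\circ$ for $n\ge1$, and $\Psi\circ X_0>0$ on $K_0$.
\end{enumerate}
The number $\epsilon_n>0$ is chosen once $X_{n-1}$ and $K_{n-1}$ are known. We require $\epsilon_n<\epsilon_{n-1}/2$, where $\epsilon_0=\epsilon$. We also require that every map within $2\epsilon_n$ of $X_{n-1}$ in $C^1(K_{n-1})$ be an immersion on $K_{n-1}$ and satisfy inequality (c) for the index $n-1$.

The conditions hold for $n=0$. Given the data of index $n-1$, apply Lemma \ref{lem:main} with $c=n-1$, $c'=n$, $L=L_n\cup M_{n-1}$ and $\epsilon_n$ to get $M_n$, $P_n$ and $X_n$. By property (2) and Lemma \ref{lem:stable}, $\{x\in M_n\setminus P_n:\Psi(X_n(x))\le n\}$ is a compact subset of $M_n^\circ$. Choose a region $K_n\subset M_n^\circ$ whose interior contains this set and $K_{n-1}\cup L_n$. Then (a), (b) and (c) hold.

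By (b), the $X_n$ converge in $C^1$ on compact sets to a conformal harmonic map $X:\Ncal\to\R^3$ with flux $\pgot$, and $\|X-X_n\|_{1,K_n}<2\epsilon_{n+1}$ for all $n\ge0$. Hence $X$ is an immersion and $\|X-Y\|_{1,K}<\epsilon$. Finally, $\Psi\circ X>0$ on $K_0$, and $\Psi\circ X>n-1$ on $K_n\setminus K_{n-1}^\circ$ for all $n\ge1$. So $\Psi\circ X$ is positive and proper.
\end{proof}

Theorem I follows by taking for $K$ a closed coordinate disc, and for $Y$ a small piece of a catenoid in $\{x_3>0\}$.

\section{Half Space Theorems below the Critical Growth}\label{sec:sharp}

We finish by showing that both cases of Theorem I are sharp.

\begin{theorem}\label{th:sharp}
Let $X=(Z,h):\Ncal\to\R^3$ be a proper conformal minimal immersion. Assume one of the following.
\begin{enumerate}[\rm(1)]
\item $h\ge-f(|Z|)$ for a continuous $f:[0,\infty)\to\R$ with $\liminf_{r\to\infty}f(r)/\log r\le0$.
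\item $h\ge-a(\re Z-b|\im Z|)^+$ for some $a,b>0$.
\end{enumerate}
Then $X(\Ncal)$ is a horizontal plane.
\end{theorem}

\begin{proof}
By the Half Space Theorem \cite{HM}, it is enough to bound $h$ from below.

(1) Fix $m>\max_{[0,1]}f$, so that $|Z|>1$ on $\Omega=\{h\le-m\}$. Suppose that $h(x_0)<-m$. For small $t\in(0,1)$, the function
\[
k=h+t\arcosh(|Z|/t):\Omega\to\R
\]
satisfies $k(x_0)<-m$. Choose $R>|Z(x_0)|$ with $t\log R-f(R)\ge-m$. The set $\Omega\cap\{|Z|\le R\}$ is compact because $X$ is proper, and $k\ge-m$ at those of its points where $h=-m$ or $|Z|=R$. So the points where $k$ attains its minimum on this set form a nonempty compact subset of the open set $\{h<-m,\ |Z|<R\}$. At each of them the surface touches a catenoid from above. By the tangency principle, $k$ is constant nearby. Thus $\Ncal$ has a nonempty compact open subset, which is impossible.

(2) Suppose that $\Omega=\{h<0\}$ is not empty. On $\Omega$ we have $b|\im Z|<\re Z$ and $|h|\le a\re Z$, so $0<|X|\le C\re Z$ for a constant $C$. Put $\rho=2C\re Z-|X|\ge|X|$. In the induced metric,
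\[
\Delta\rho=-\frac{2-|\nabla|X||^2}{|X|}\le-\frac1{|X|},\qquad|\nabla\rho|\le2C+1.
\]
With $s=(2C+1)^{-2}$ it follows that
\[
\Delta\rho^{1+s}=(1+s)\rho^{s-1}\big(\rho\Delta\rho+s|\nabla\rho|^2\big)\le0 .
\]
For $t>0$, the function $h+t\rho^{1+s}$ is continuous on $\overline\Omega$ and superharmonic on $\Omega$. It is nonnegative on $\partial\Omega$ and, by properness, outside a compact set. So it is nonnegative on $\Omega$. Letting $t\to0$ gives $h\ge0$ on $\Omega$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem II]
If (a) holds, there are $a,C>0$ with $f(r)\ge a\log(1+r)-C$ for all $r\ge0$. The immersions given by case (log) of Theorem I, translated upwards by $C$, then give (c). Applying (c) to the unit disc gives (b), because a proper flat minimal immersion is a covering of a plane. Finally, (b) implies (a) by Theorem \ref{th:sharp}(1), after passing to the orientable double cover if necessary.
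\end{proof}

\end{document}
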